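\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corol}[equation]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\trid}{\triangleright}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sy}{\mathbb S}
\newcommand{\nic}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
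\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[On the cohomology of Nichols algebras]
{On the cohomology of Nichols algebras and finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Betti numbers of every finite tensor category over $\CC$,
and so of every finite dimensional complex Hopf algebra, grow at most like
$n^{c\log n}$. For a finite dimensional Nichols algebra over a finite group,
such as those given by racks and $2$-cocycles, we find the Poincar\'e series
of the cohomology: it is rational, and its poles are roots of unity. It follows
that every finite dimensional pointed Hopf algebra over $\CC$ has finite
complexity. We also show that the Yoneda algebra of the associated Drinfeld
double is generated in degrees $0$ and $1$.
\end{abstract}
\maketitle

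\section{Introduction}

A \emph{rack} is a set $X$ with an operation $\trid$ such that every map
$y\mapsto x\trid y$ is an automorphism of $(X,\trid)$. Given
$q:X\times X\to\CC^\times$, the operator
$$c(x\otimes y)=q(x,y)\,(x\trid y)\otimes x$$
on $\CC X\otimes\CC X$ satisfies the braid equation precisely when $q$ is a
$2$-cocycle of $X$. It then defines a graded algebra, the \emph{Nichols algebra}
$\nic(X,q)$. Nichols algebras are the building blocks of finite dimensional
pointed Hopf algebras, and this is how rack cohomology entered Hopf algebra
theory \cite{ag,as}.

Etingof and Gra\~na \cite{eg} found the Betti numbers of finite racks. In degree
two, their theorem leaves only finitely many cocycles on a connected rack, up to
scalars and coboundaries. They also asked whether a certain modular cohomology
ring of $X$ is finitely generated, and whether its Poincar\'e series is rational
(see Remark \ref{rm:inv}; for modular rack cohomology, see \cite{cl,no}).
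Here we ask these questions about the algebras that racks produce.

In this setting they belong to a conjecture of Etingof and Ostrik \cite{eo}: the
cohomology ring of a finite tensor category is finitely generated, and its
cohomology with any coefficients is a finitely generated module over this ring.
The conjecture predicts that the Poincar\'e series is rational with poles at
roots of unity, so that the Betti numbers grow polynomially. It is known for
finite group schemes \cite{fs}, for small quantum groups \cite{gk}, for large
classes of pointed Hopf algebras with abelian group \cite{mpsw,aapw}, and for
particular Nichols algebras of racks \cite{sv}. The results on pointed Hopf
algebras depend on classifications or on explicit presentations. As far as we
know, nothing better than the trivial exponential bound was available in general,
even for pointed Hopf algebras.

We prove the numerical prediction of the conjecture for all finite dimensional
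Nichols algebras over finite groups (Theorem \ref{th:series}), and deduce
polynomial growth for all finite dimensional pointed Hopf algebras over $\CC$
(Corollary \ref{co:pointed}). For an arbitrary finite tensor category over $\CC$
we prove the bound $n^{c\log n}$ (Theorem \ref{th:growth}). No classification is
used. We do not prove that the cohomology rings are finitely generated. We do
prove that the Yoneda algebra of the Drinfeld double attached to a Nichols algebra
is generated in degrees $0$ and $1$ (Theorem \ref{th:double}). For small quantum
groups, under restrictions on the root of unity, this goes back to \cite{ajs}.

There are two independent arguments. The first bounds $\Ext^n$ by the multiplicity
of the sign character of the braid group in an $n$-th tensor power, and bounds this
multiplicity by cabling. Its use of large Young diagrams follows Deligne \cite{de}.
The second applies the theory of weights to the perverse sheaves which Kapranov and
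Schechtman \cite{ks} attach to braided Hopf algebras; see also \cite{bfs,etw}.
It follows the pattern of Kazhdan--Lusztig theory \cite{kl,bb,bgs,cps}.
For diagonal braidings, Sawin and Whitehead \cite{sw} have used these sheaves to
relate cohomology to multiple Dirichlet series.

\section{Definitions and notation}

The ground field is $\CC$. We write $\BB_n$ and $\Sy_n$ for the braid and
symmetric groups.

We use the following facts about a finite tensor category $\cA$, from \cite{eo}.
The tensor product is exact. Projective and injective objects coincide, and they
form a tensor ideal. The Drinfeld center $Z(\cA)$ is a finite braided tensor
category, and the forgetful functor $Z(\cA)\to\cA$ is exact and preserves
projective objects.

Let $G$ be a finite group and let $\cC$ be the category of finite dimensional
Yetter--Drinfeld modules over $G$, that is, of modules over the double $D(G)$.
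It is braided and semisimple. Let $\Lambda$ be the finite set of its simple
objects. Braid groups act on tensor powers in $\cC$ through finite quotients,
since the braiding of the regular $D(G)$-module permutes a basis.

For $V\in\cC$, the \emph{Nichols algebra} $B=\nic(V)$ is the connected graded
Hopf algebra in $\cC$ which is generated by $B_1=V$ and has no primitive elements
of higher degree. \emph{We always assume that $\dim B<\infty$.} Let $H=B\#\CC G$
be its bosonization and $D$ the Drinfeld double of $H$.

We recall the representation theory of $D$; see \cite{pv,bt}. The algebra $D$ is
$\ZZ$-graded and has a triangular decomposition $D=B\otimes D(G)\otimes B^-$, where
$B^-$ lives in nonpositive degrees. Graded $D$-modules are the same as graded
Yetter--Drinfeld modules over $B$ in $\cC$.

Let $W\in\cC$ be placed in degree $d$. The \emph{Verma module} $\Delta(W)$ is
induced from $D(G)\otimes B^-$, and $\nabla(W)$ is coinduced from $B\otimes D(G)$.
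Both live in degrees $\ge d$ and have $W$ in degree $d$, and
$\Delta(W)=B\otimes W$ is free over $B$. The image $L(W)$ of
$\Delta(W)\to\nabla(W)$ is the head of $\Delta(W)$ and the socle of $\nabla(W)$.
It is the only graded module which is generated by its lowest component $W$ and
has no nonzero submodule in degrees $>d$.

Unless stated otherwise, $\lambda\in\Lambda$ is placed in degree $0$, and
$\langle e\rangle$ raises degrees by $e$. The $L(\lambda)$ are the simple
$D$-modules, the $L(\lambda)\langle e\rangle$ are the simple graded ones, and
$L(\one)=\CC$. For a graded $D$-module $Y$ we put
$$\Tor_i(Y)=\Tor_i^B(\CC,Y).$$
This is a graded object of $\cC$, dual to $\Ext^i_B(Y,\CC)$.

\section{The growth of cohomology}

\begin{thm}\label{th:growth}
Let $M,N$ be objects of a finite tensor category $\cA$ over $\CC$. There is a
constant $c$ such that $\dim\Ext^n_\cA(M,N)\le n^{c\log n}$ for all $n\ge2$.
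\end{thm}

In the next three lemmas $\cD$ is a finite braided tensor category. Let $\Sigma$
be the direct sum of its simple objects and $I$ the injective hull of $\Sigma$.
For $M\in\cD$, the group $\BB_n$ acts on $\Hom(M^{\otimes n},I)$. Let $R_n(M)$ be
the direct sum of those composition factors of this representation on which pure
braids act trivially. It is a representation of $\Sy_n$. We write $U\le U'$ if the
representation $U$ embeds in $U'$.

\begin{lemma}\label{lm:R}
There is an integer $b$ such that the following hold for all $n$.
\begin{enumerate}
\item If $M$ has length at most $m$, then
$R_n(M)\le R_n(\Sigma)\otimes(\CC^m)^{\otimes n}$.
\item $R_{n+1}(\Sigma)|_{\Sy_n}\le R_n(\Sigma)^{\oplus b}$.
\item $R_{2n}(\Sigma)|_{\Sy_n}\le R_n(\Sigma\otimes\Sigma)$, where $\Sy_n$
permutes the $n$ consecutive pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A composition series of $M$ induces a filtration of $M^{\otimes n}$. By
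naturality of the braiding it is $\BB_n$-stable, with associated graded object
$(\gr M)^{\otimes n}$. As $\Hom(-,I)$ is exact, $R_n(M)=R_n(\gr M)$. Now $\gr M$
is a summand of $\Sigma\otimes\CC^m$, and
$$\Hom((\Sigma\otimes\CC^m)^{\otimes n},I)\simeq
\Hom(\Sigma^{\otimes n},I)\otimes(\CC^m)^{\otimes n},$$
where $\BB_n$ acts on the last factor through $\Sy_n$. If pure braids act
nontrivially on a simple $\BB_n$-module $U$, then by Clifford's theorem $U$ has no
trivial composition factor over the pure braid group. The same then holds for
$U\otimes(\CC^m)^{\otimes n}$. This proves (1).

(2) We have $\Hom(\Sigma^{\otimes(n+1)},I)\simeq
\Hom(\Sigma^{\otimes n},I\otimes\Sigma^*)$ as $\BB_n$-modules. The object
$I\otimes\Sigma^*$ is injective, so it is a summand of $I^{\oplus b}$ for some $b$.

(3) The action of $\BB_n$ on $(\Sigma\otimes\Sigma)^{\otimes n}$ is the restriction
of the action of $\BB_{2n}$ along the homomorphism which doubles every strand.
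This homomorphism takes pure braids to pure braids.
\end{proof}

\begin{lemma}\label{lm:mult}
For each $M\in\cD$ there is a constant $c$ such that, for $n\ge2$, every
irreducible representation has multiplicity at most $n^{c\log n}$ in $R_n(M)$.
\end{lemma}

\begin{proof}
Let $S^\alpha$ be the irreducible representation given by a partition $\alpha$.
By Lemma \ref{lm:R}(2), $\dim R_n(\Sigma)\le b^n$. By the same statement and the
branching rule, if $S^\alpha$ occurs in $R_n(\Sigma)$ and $\beta\subset\alpha$, then
$S^\beta$ occurs in $R_{|\beta|}(\Sigma)$.

Fix an integer $k\ge6b$, and let $\beta$ be the $k\times k$ square. The hook length
formula gives
$$\dim S^\beta\ge\frac{(k^2)!}{(2k)^{k^2}}>\Big(\frac k6\Big)^{k^2}\ge b^{k^2}.$$
So no $\alpha$ occurring in $R_n(\Sigma)$ contains this square, and
$\alpha_{k+1}\le k$. Every such $S^\alpha$ occurs in $U^{\otimes n}$, where $U$ is
the super vector space $\CC^{k|k}$ \cite{br}. Thus, if $\tau(n)$ is the largest
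multiplicity in $R_n(\Sigma)$, then $R_n(\Sigma)\le(U^{\otimes n})^{\oplus\tau(n)}$.

For a super vector space $U'$ of total dimension $u$, the algebra
$\End_{\Sy_n}(U'^{\otimes n})$ is the $n$-th symmetric power of the super vector
space $\End U'$. Its dimension is at most $(n+1)^{u^2}$, and this bounds all
multiplicities in $U'^{\otimes n}$. Take $U'=U\otimes\CC^m$ and use
Lemma \ref{lm:R}(1). We get, for $M$ of length $m$,
\begin{equation}\label{eq:mult}
[R_n(M):S^\alpha]\le\tau(n)\,(n+1)^{(2km)^2}.
\end{equation}

The largest multiplicity in a representation can only grow under restriction.
Hence parts (2) and (3) of Lemma \ref{lm:R}, together with \eqref{eq:mult} for
$\Sigma\otimes\Sigma$, give a constant $\gamma$ such that
$$\tau(n+1)\le b\,\tau(n),\qquad \tau(2n)\le(n+1)^\gamma\,\tau(n).$$
So $\tau(n)\le b\,n^\gamma\,\tau(\lfloor n/2\rfloor)$ for $n\ge2$, and therefore
$\tau(n)\le\tau(1)(b\,n^\gamma)^{\log_2n}$. The lemma follows from \eqref{eq:mult}.
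\end{proof}

Choose an exact sequence $0\to\Omega\to P\to\one\to0$ in $\cD$ with $P$ projective.

\begin{lemma}\label{lm:sign}
If $N$ is simple, then $\dim\Ext^n_\cD(\one,N)$ is at most the multiplicity of the
sign representation in $R_n(\Omega)$.
\end{lemma}

\begin{proof}
Let $\xi:\one\to\Omega[1]$ be the class of the chosen sequence in the derived
category. Up to sign, $\xi^{\otimes n}$ is the class of the exact sequence
$$0\to\Omega^{\otimes n}\to P\otimes\Omega^{\otimes(n-1)}\to\cdots\to
P\otimes\Omega\to P\to\one\to0,$$
whose middle terms are projective. Hence the map
$$\Hom(\Omega^{\otimes n},N)\to\Ext^n(\one,N),\qquad f\mapsto f\circ\xi^{\otimes n},$$
is surjective. The braiding extends to the derived category, with the usual sign
rule. Since $c_{\one,\one}$ is the identity, naturality gives
$c_{\Omega,\Omega}\circ(\xi\otimes\xi)=-\xi\otimes\xi$. So $\Ext^n(\one,N)$ is a
quotient of the $\BB_n$-module $\Hom(\Omega^{\otimes n},N)$ on which $\BB_n$ acts
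by the sign character. Finally, $\Hom(\Omega^{\otimes n},N)$ is a submodule of
$\Hom(\Omega^{\otimes n},I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:growth}]
Let $\cD=Z(\cA)$, and let $P_\bullet$ be the minimal projective resolution of
$\one$ in $\cD$. The number of indecomposable summands of $P_n$ is
$\dim\Ext^n_\cD(\one,\Sigma)$. By Lemmas \ref{lm:mult} and \ref{lm:sign} it is at
most $n^{c'\log n}$ for some $c'$. The image of $P_\bullet$ in $\cA$ is a projective
resolution of $\one$. So
$\Ext^n_\cA(M,N)=\Ext^n_\cA(\one,N\otimes M^*)$ is a subquotient of
$\Hom_\cA(P_n,N\otimes M^*)$. As $\cD$ has finitely many indecomposable projective
objects, the theorem follows.
\end{proof}

\section{The structure of Verma modules}

We return to the Nichols algebra $B=\nic(V)$.

\begin{thm}\label{th:verma}
For each $\lambda\in\Lambda$, the module $\Delta=\Delta(\lambda)$ has a finite
filtration $\Delta=\Delta^0\supset\Delta^1\supset\cdots$ by graded submodules with
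the following properties, where $\Delta^{[r]}=\Delta^r/\Delta^{r+1}$.
\begin{enumerate}
\item Each $\Delta^{[r]}$ is semisimple, and $\Delta^{[0]}=L(\lambda)$.
\item For each $s>0$, in the Grothendieck group of graded objects of $\cC$,
$$\sum_{i+r=s}(-1)^r\,[\Tor_i(\Delta^{[r]})]=0.$$
\item The map $\Tor_i(\Delta^1)\to\Tor_i(\Delta^{[1]})$ is injective for all $i$.
\end{enumerate}
\end{thm}

We first recall the theorem of Kapranov and Schechtman. For an open set
$U\subset\CC$, let $Z_n(U)$ be its $n$-th symmetric power. Put
$Z_n=Z_n(\CC)\simeq\CC^n$, stratified by multiplicities of points. Let $\cV$ be a
$\CC$-linear abelian braided category with exact tensor product. A
\emph{factorizable system} is a sequence of $\cV$-valued perverse sheaves $\cF_n$ on
$Z_n$, constructible for this stratification, with coherent isomorphisms
$$\cF_{n_1+\cdots+n_l}|_{Z_{n_1}(U_1)\times\cdots\times Z_{n_l}(U_l)}
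\simeq\cF_{n_1}\boxtimes\cdots\boxtimes\cF_{n_l}$$
for disjoint discs $U_1,\ldots,U_l$. The results of \cite[\S3.3]{ks} are as follows.
\begin{itemize}
\item There is an equivalence, compatible with exact braided functors of $\cV$,
between graded bialgebras $A=\bigoplus_{n\ge0}A_n$ in $\cV$ with $A_0=\one$ and
factorizable systems.
\item If $A$ corresponds to $\cF$, then naturally in $A$ one has
$\Tor^A_j(\one,\one)_n\simeq H^{-j}((\cF_n)_0)$, where $(\cF_n)_0$ is the stalk at
the origin.
\item The Nichols algebra of $V$ corresponds to the intermediate extensions of the
local systems on the open strata given by the action of $\BB_n$ on $V^{\otimes n}$
(twisted by the sign character).
\end{itemize}
From now on $\cF$ is the system corresponding to $B$.

We need a version for modules. Call a sequence $\cP=(\cP_n)_{n\ge1}$ of
$\cC$-valued constructible perverse sheaves an \emph{$\cF$-module} if it is equipped
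with coherent isomorphisms
\begin{equation}\label{eq:fact}
\cP_{a+b}|_{Z_a(U)\times Z_b(U')}\simeq
(\cP_a\boxtimes\cF_b)\oplus(\cF_a\boxtimes\cP_b),
\end{equation}
and likewise for more discs (we put $\cP_0=0$). The $\cF$-modules form an abelian
category, in which kernels and cokernels are computed termwise.

\begin{prop}\label{pr:dict}
There is an exact equivalence $Y\mapsto\cP(Y)$ from positively graded $D$-modules
with finite dimensional components to $\cF$-modules, and a natural isomorphism
$$\Tor_i(Y)_n\simeq H^{-i-1}(\cP_n(Y)_0).$$
\end{prop}

\begin{proof}
Let $\cV$ be the category of objects $W_0\oplus W_1\ep$, where $W_0,W_1\in\cC$, with
the tensor product and braiding of $\cC$ and the rule $\ep^2=0$. The factorizable
systems in $\cV$ of the form $\cF\oplus\cP\ep$ are the $\cF$-modules. The graded
bialgebras in $\cV$ of the form $A=B\oplus M\ep$ are the positively graded Hopf
bimodules $M$ over $B$. By \cite{bd}, these are the objects $M=Y\otimes B$, with $Y$
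a Yetter--Drinfeld module over $B$. This gives the equivalence. It is exact because
both categories are abelian.

The coefficient of $\ep$ in the reduced bar complex of $A$ is the two-sided bar
complex computing $\CC\otimes^L_BM\otimes^L_B\CC$, shifted by one. As a right
$B$-module $M$ is free, and $M\otimes_B\CC=Y$. So the coefficient of $\ep$ in
$\Tor^A_{i+1}(\one,\one)$ is $\Tor_i(Y)$.
\end{proof}

\begin{lemma}\label{lm:ss}
If every perverse sheaf $\cP_n(Y)$ is semisimple, then $Y$ is semisimple.
\end{lemma}

\begin{proof}
Let $\cP^{(d)}_n$ be the sum of the simple summands of $\cP_n(Y)$ whose support has
dimension $n-d+1$. The sheaf $\cF_b$ is an intermediate extension with support of
dimension $b$. Thus $\cP_a^{(d)}\boxtimes\cF_b$ is a sum of intermediate extensions
with supports of dimension $a+b-d+1$. Over any open set, there are no nonzero maps
between intermediate extensions whose supports have different dimensions. So
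\eqref{eq:fact} respects the decomposition by $d$. Hence $Y=\bigoplus_dY^{(d)}$,
with $\cP(Y^{(d)})=\cP^{(d)}$.

Let $Y'$ be a nonzero subquotient of $Y^{(d)}$, and let $e$ be its lowest degree.
Then $\Tor_\bullet(Y')$ vanishes in degrees $<e$, but not in degree $e$. By
Proposition \ref{pr:dict} and factorization, $\cP_e(Y')$ has zero stalk at every
divisor consisting of at least two distinct points, and nonzero stalk at the origin.
So its support is the smallest stratum, which is a line. It is a subquotient of
$\cP_e^{(d)}$, and hence $e=d$.

It follows that $Y^{(d)}$ is generated by its component $W$ of degree $d$, and has no
nonzero submodule in higher degrees. Thus $Y^{(d)}=L(W)$, which is semisimple.
\end{proof}

We use Saito's mixed Hodge modules \cite{sa}, through the following standard
properties. Pure objects are semisimple as perverse sheaves. Intermediate extensions
and direct images under finite maps preserve purity. The functors $f^*$ and $f_!$ do
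not raise weights, and $f_*$ does not lower them.

A complex local system with finite monodromy is a summand of the complexification of
a rational one with finite monodromy, which is a polarizable variation of Hodge
structure of type $(0,0)$. All maps of such rational local systems are Hodge
morphisms. So the weight filtrations below are defined for complex local systems
with finite monodromy, and are functorial in them. In particular, they are
compatible with the action of $D(G)$.

\begin{lemma}\label{lm:pure}
Let $\cQ$ be a pure Hodge module of weight $w$ on $Z_n$, constructible for our
stratification. Then $H^j(\cQ_0)$ is pure of weight $w+j$.
\end{lemma}

\begin{proof}
Dilations preserve the strata and contract $Z_n$ to the origin. So the restriction
$H^j(Z_n,\cQ)\to H^j(\cQ_0)$ is an isomorphism. Its source has weights $\ge w+j$,
and its target has weights $\le w+j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:verma}]
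In this proof we place $\lambda$ in degree $1$.

We begin by identifying $\cP(\Delta)$. Let $\widetilde Z_n=\CC\times Z_{n-1}$ be the
space of divisors with a marked point, and let $\pi:\widetilde Z_n\to Z_n$ be the
finite map forgetting the mark. Let $\iota:O_n\to\widetilde Z_n$ be the open set where
the marked point differs from all the others. It is the complement of a principal
divisor.

The coefficient of $\ep$ in $(V\oplus\lambda\ep)^{\otimes n}$ gives a local system on
the open stratum of $Z_n$. It has the form $\pi_*\cK_n$, where the marked point records
the position of $\lambda$. The monodromy of $\cK_n$ is finite. Let $IC_n$ be the
intermediate extension of $\cK_n[n]$ to $O_n$, which is pure of weight $n$, and put
$$\cG_n=\pi_*\iota_!IC_n.$$
This is a mixed Hodge module of weights $\le n$.

The preimage of $Z_a(U)\times Z_b(U')$ in $\widetilde Z_{a+b}$ has two components,
according to the disc containing the marked point. On the first one, the open set
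$O_{a+b}$ is the product of the corresponding open set for $U$ with $Z_b(U')$, and
similarly on the second. Intermediate extension and $\iota_!$ commute with external
products and with restriction to classical open subsets. This holds also for Hodge
modules, where both operations are local in the classical topology
\cite[\S\S2, 3]{sa}.

Therefore the factorization isomorphisms of the local systems extend canonically to
coherent isomorphisms \eqref{eq:fact} for $\cG$, which respect the weight filtrations
$\mathsf W$. As $\cF_b$ is pure of weight $b$,
$$\mathsf W_{a+b-r}(\cG_a\boxtimes\cF_b)=(\mathsf W_{a-r}\cG_a)\boxtimes\cF_b.$$
So $\cG$ is an $\cF$-module, and for each $r$ the sheaves $\mathsf W_{n-r}\cG_n$ form
an $\cF$-submodule.

By Proposition \ref{pr:dict}, $\cG=\cP(Y)$ for some $Y$. We have $(\cG_n)_0=0$ for
$n\ge2$, since the point above the origin is not in $O_n$. Also
$(\cG_1)_0=\lambda[1]$. Hence $\Tor_0(Y)=\lambda$ and $\Tor_1(Y)=0$. Thus $Y$ is the
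free $B$-module on its lowest component $\lambda$, and the canonical map
$\Delta\to Y$ is an isomorphism. Define $\Delta^r\subset\Delta$ by
$$\cP_n(\Delta^r)=\mathsf W_{n-r}\cG_n.$$
These submodules have zero intersection and $\dim\Delta<\infty$, so the filtration
is finite.

(1) The sheaf $\cP_n(\Delta^{[r]})$ is pure of weight $n-r$. So $\Delta^{[r]}$ is
semisimple, by Lemma \ref{lm:ss}. Since $\cG_1$ is pure of weight $1$, the module
$\Delta^1$ vanishes in degree $1$. Hence $\Delta^{[0]}$ is a nonzero semisimple
quotient of $\Delta$, and it equals $L(\lambda)$. This also proves (2) and (3) in
degree $1$. We now work in a degree $n\ge2$.

(2) By Lemma \ref{lm:pure}, $\Tor_i(\Delta^{[r]})_n$ is pure of weight $n-1-(i+r)$.
Euler characteristics of stalks are additive in the Grothendieck group of mixed Hodge
structures with an action of $D(G)$. The stalk $(\cG_n)_0$ is zero. Taking the part
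of weight $n-1-s$, we obtain
$\sum_{i+r=s}(-1)^{i}[\Tor_i(\Delta^{[r]})_n]=0$, which is (2).

(3) Since $(\cG_n)_0=0$, the connecting map
$\Tor_{i+1}(\Delta^{[0]})_n\to\Tor_i(\Delta^1)_n$ on stalks is an isomorphism. So
$\Tor_i(\Delta^1)_n$ is pure of weight $n-i-2$. The sheaf $\cP_n(\Delta^2)$ has weights
$\le n-2$, so $\Tor_i(\Delta^2)_n$ has weights $\le n-i-3$. Hence the map
$\Tor_i(\Delta^2)\to\Tor_i(\Delta^1)$ is zero, and the long exact sequence gives (3).
\end{proof}

\section{Cohomology of finite dimensional Nichols algebras}

Define two matrices, indexed by $\Lambda$, by
\begin{align*}
A_{\lambda\mu}(v,t)&=\sum_{r,e}\,
 [\Delta(\lambda)^{[r]}:L(\mu)\langle e\rangle]\,v^rt^e,\\
P_{\lambda\mu}(v,t)&=\sum_{i,n}\,[\Tor_i(L(\lambda))_n:\mu]\,v^it^n.
\end{align*}
The entries of $A$ are polynomials, and $A(0,t)$ is the identity. The bigraded
Poincar\'e series of $H^\bullet(B,\CC)$ is
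$\sum_\mu P_{\one\mu}(v,t)\dim\mu$.

\begin{thm}\label{th:series}
For every finite dimensional Nichols algebra $B$ over a finite group,
$$P(v,t)=A(-v,t)^{-1}.$$
The series $P_{\lambda\mu}(v,1)$ are rational functions whose poles are roots of
unity. In particular, $\dim H^i(B,\CC)$ and $\dim H^i(B\#\CC G,\CC)$ are
quasi-polynomial functions of $i$ for large $i$.
\end{thm}

We draw two consequences first.

\begin{corol}\label{co:rack}
Let $X$ be a finite connected quandle and $q$ a $2$-cocycle with values in
$\CC^\times$. If $\nic(X,q)$ is finite dimensional, then the Poincar\'e series of its
cohomology is rational, with poles at roots of unity.
\end{corol}

\begin{proof}
By \cite[Corollary 4.3]{eg}, the group $H_2(X,\ZZ)$ has rank one. The cycle $(x,x)$ has
infinite order, as it pairs nontrivially with a constant integral cocycle. Since
$\nic(\CC x)\subset\nic(X,q)$ is finite dimensional, $q(x,x)$ is a root of unity. So
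the class of $q$ in $\Hom(H_2(X,\ZZ),\CC^\times)$ has finite order. After rescaling the
basis of $\CC X$, we may assume that $q$ takes values in the roots of unity.

The operators $g_x:y\mapsto q(x,y)\,x\trid y$ then generate a finite group $G$, and
$g_xg_yg_x^{-1}=g_{x\trid y}$. Giving $x$ the degree $g_x$ makes $\CC X$ a
Yetter--Drinfeld module over $G$ with the required braiding.
\end{proof}

\begin{corol}\label{co:pointed}
Let $K$ be any finite dimensional pointed Hopf algebra over $\CC$, and let $M,N$ be
finite dimensional $K$-modules. Then $\dim\Ext^i_K(M,N)$ is bounded by a polynomial
in $i$.
\end{corol}

\begin{proof}
Using the minimal resolution of $\CC$, as in the proof of Theorem \ref{th:growth}, it
is enough to bound $\dim\Ext^i_K(\CC,N)$. By the spectral sequence of a filtered bar
complex, such dimensions can only increase on passing to an associated graded algebra.

For the coradical filtration we have $\gr K=R\#\CC G$, where $G$ is the group of
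grouplike elements and $R$ is a connected graded Hopf algebra in $\cC$ with all
primitive elements in degree one \cite{as}. Give $N$ the trivial filtration. Then
$\dim\Ext^i_K(\CC,N)\le\dim N\cdot\dim H^i(R,\CC)$.

The algebra $R$ need not be a Nichols algebra a priori. Replace it by its associated
graded Hopf algebra for the powers of the augmentation ideal, then replace the result
by its associated graded Hopf algebra for the coradical filtration, and so on
alternately. A step of the first kind produces an algebra generated in degree one. It
enlarges the component of degree one unless the input was already generated in degree
one. A step of the second kind produces an algebra with all primitive elements in
degree one. It enlarges the component of degree one unless the input already had this
property.

Thus each step enlarges the component of degree one, unless its input is a Nichols
algebra. The total dimension does not change, so we reach a finite dimensional Nichols
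algebra $B$. Then $\dim H^i(R,\CC)\le\dim H^i(B,\CC)$, and Theorem \ref{th:series}
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:series}]
By Theorem \ref{th:verma}(1), the $(\lambda,\nu)$ entry of $A(-v,t)P(v,t)$ is
$$\sum_{r,i,n}(-1)^r\,[\Tor_i(\Delta(\lambda)^{[r]})_n:\nu]\,v^{r+i}t^n.$$
By Theorem \ref{th:verma}(2), only $r=i=0$ contributes. As
$\Tor_0(L(\lambda))=\lambda$, the entry is $\delta_{\lambda\nu}$.

It follows that $f(v)=P_{\lambda\mu}(v,1)$ is rational, with denominator dividing
$\det A(-v,1)\in1+v\ZZ[v]$. So the inverses of its poles are algebraic integers, and
they form a set stable under Galois conjugation. By Shapiro's lemma,
$$\Ext^i_B(L(\lambda),\CC)=\Ext^i_H(L(\lambda),\Hom_B(H,\CC)).$$
Theorem \ref{th:growth}, applied to the category of $H$-modules, shows that $f$
converges for $|v|<1$. Hence these algebraic integers have absolute value at most
$1$. By Kronecker's theorem they are roots of unity.

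The Poincar\'e series of $H^\bullet(B,\CC)$ and of
$H^\bullet(B\#\CC G,\CC)=H^\bullet(B,\CC)^G$ are linear combinations of the
$P_{\one\mu}(v,1)$. This gives the last assertion.
\end{proof}

\begin{remark}
Let $B=\CC[x]/(x^\ell)$ and $G=\ZZ/\ell$, so that $H$ is a Taft algebra. The layers of
$\Delta(\one)$ are $L(\one)$ and $L(V)\langle1\rangle$. Those of $\Delta(V)$ are $L(V)$
and $L(\one)\langle\ell-1\rangle$. Inverting the resulting $2\times2$ matrix gives the
familiar series $(1+vt)/(1-v^2t^\ell)$ for $H^\bullet(B,\CC)$.
\end{remark}

\begin{remark}\label{rm:inv}
The ring considered in \cite{eg} is the cohomology $H^\bullet_{\rm inv}(X,\mathbf k)$ of
invariant rack cochains under concatenation, where $\mathbf k$ has characteristic $p$.
It need not be finitely generated.

Take $X=\ZZ/p$ with $x\trid y=y+1$. An invariant $n$-cochain is a function of $n-1$
consecutive differences. In these coordinates the differential is, up to sign, the
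cobar differential of $\mathbf k[\ZZ/p]$ with the product $a*b=a(1-g)b$, where $g$ is
the generator. This algebra is the augmentation ideal of
$\Gamma=\mathbf k[u]/(u^{p+1})$. So
$H^n_{\rm inv}=\Ext^{n-1}_\Gamma(\mathbf k,\mathbf k)\ne0$ for all $n\ge1$.
Concatenation becomes $(f,f')\mapsto f\xi f'$, where $\xi$ spans $\Ext^1_\Gamma$. The
algebra $\Ext^\bullet_\Gamma(\mathbf k,\mathbf k)$ is commutative and $\xi^2=0$, so every
product of three classes of positive degree vanishes.
\end{remark}

\section{A relation with the Drinfeld double}

Let $S=\bigoplus_{\lambda\in\Lambda}L(\lambda)$ be the sum of the simple $D$-modules.

\begin{thm}\label{th:double}
The Yoneda algebra $\Ext^\bullet_D(S,S)$ is generated in degrees $0$ and $1$. For all
simple $D$-modules $L,L'$, the Poincar\'e series of $\Ext^\bullet_D(L,L')$ is rational,
with poles at roots of unity.
\end{thm}

Ungraded $\Ext$ groups are direct sums of graded ones over all shifts. We may therefore
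work in the bounded derived category of finite dimensional graded $D$-modules.
In the rest of this section, ``degree'' refers to the grading of the modules.

Call a morphism between sums of shifts of simple modules \emph{good} if its components
are linear combinations of products of classes in $\Ext^0$ and $\Ext^1$ between simple
modules. We extend $\Delta$, $\nabla$ and $L$ to complexes in $\cC$. Since $\cC$ is
semisimple, such complexes are sums of shifts of objects.

For $W$ in degree $d$, adjunction gives
\begin{equation}\label{eq:adj}
\begin{aligned}
\Ext^i(Y,\nabla(W))&=\Hom_\cC(\Tor_i(Y)_d,W),\\
\Ext^i(\Delta(W),Y)&=\Hom_\cC(W,H^i(B^-,Y)_d).
\end{aligned}
\end{equation}
If $Y$ lives in degrees $\ge e$, then $\Tor_i(Y)$ and $H^i(B^-,Y)$ live in degrees
$\ge e+i$. Let $Y$ be a complex whose cohomology lives in degrees $\ge d$, and let $T$
be a complex in $\cC$ placed in degree $d$. It follows that morphisms
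$\Delta(T)\to Y$ and $Y\to\nabla(T)$ correspond bijectively to their components of
degree $d$.

\begin{lemma}\label{lm:good}
Let $L$ be a graded simple module. Every morphism $L\to\nabla(W)[i]$ lifts to a good
morphism $L\to L(W)[i]$. Every morphism $\Delta(W)\to L[i]$ factors through a good
morphism $L(W)\to L[i]$.
\end{lemma}

\begin{proof}
We may take $L=L(\lambda)$. The first assertion holds for $i=0$ because $L(W)$ is the
socle of $\nabla(W)$. Let $i\ge1$, and consider the extension of semisimple modules
$$0\to\Delta^{[1]}\to\Delta/\Delta^2\to L\to0,\qquad \Delta=\Delta(\lambda).$$
Its connecting map is the composite
$$\Tor_i(L)\to\Tor_{i-1}(\Delta^1)\to\Tor_{i-1}(\Delta^{[1]}).$$
The first arrow is injective because $\Delta$ is free over $B$, and the second is
injective by Theorem \ref{th:verma}(3). By \eqref{eq:adj}, composition with the class
of this extension maps $\Ext^{i-1}(\Delta^{[1]},\nabla(W))$ onto $\Ext^i(L,\nabla(W))$.
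The first assertion follows by induction on $i$.

Duality in $\cC$ exchanges actions and coactions. It gives an anti-equivalence between
graded Yetter--Drinfeld modules over $\nic(V)$ and over its dual $\nic(V^*)$, and this
exchanges the modules $\Delta$ and $\nabla$. So the second assertion is the first one
for $V^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:double}]
We use a standard argument for highest weight categories; compare \cite{cps}.
Fix graded simple modules $L,L'$, where $L$ has lowest degree $0$. We construct a
sequence
$$L=Y^0\to Y^1\to Y^2\to\cdots$$
of complexes such that the cohomology of $Y^d$ lives in degrees $\ge d$. Given $Y^d$,
let $T_d$ be its component of degree $d$. Define $Y^{d+1}$ by the triangle
$$\Delta(T_d)\to Y^d\to Y^{d+1}\to\Delta(T_d)[1],$$
where the first map is the identity in degree $d$.

For $e<d$ there are no nonzero maps from shifts of $\Delta(T_e)$ to complexes living in
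degrees $\ge d$. So every map from $L$ to such a complex factors uniquely through $Y^d$.
Applying this to the modules $\nabla(W)$ and using \eqref{eq:adj}, we find that
$T_d\simeq\bigoplus_a\Tor_a(L)_d[a]$.

Let $Y^d\to\nabla(T_d)$ be the map which is the identity in degree $d$. By Lemma
\ref{lm:good}, its composite with $L\to Y^d$ lifts to a good morphism $y:L\to L(T_d)$.
This factors through a map $y':Y^d\to L(T_d)$, and by uniqueness of such factorizations
$y'$ is the identity in degree $d$. So the restriction of $y'$ to $\Delta(T_d)$ is the
canonical projection.

By Lemma \ref{lm:good} again, every morphism $\Delta(T_d)\to L'[i]$ is the restriction
of $x\circ y'$ for some good $x:L(T_d)\to L'[i]$. As this holds for all $i$, we obtain
exact sequences
$$0\to\Hom(Y^{d+1},L'[i])\to\Hom(Y^d,L'[i])\to\Hom(\Delta(T_d),L'[i])\to0.$$
They filter $\Ext^i(L,L')$, and each quotient is spanned by the images of the good
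morphisms $x\circ y$.

This filtration is finite. Indeed, $H^j(Y^d)=0$ for $j>0$, and the first $i+1$ terms of
a minimal injective resolution of $L'$ are finite dimensional. So $\Hom(Y^d,L'[i])=0$
for large $d$. Hence all elements of $\Ext^i(L,L')$ are good, which is the first
assertion.

Finally, sum over all shifts of $L'$. For $L=L(\lambda)$, the filtration and
\eqref{eq:adj} give
$$\sum_i\dim\Ext^i_D(L,L')\,v^i=\sum_{\mu\in\Lambda}P_{\lambda\mu}(v,1)
\sum_j[H^j(B^-,L'):\mu]\,v^j.$$
By duality, each inner sum is an entry of the matrix $P(v,1)$ for $\nic(V^*)$. The
second assertion now follows from Theorem \ref{th:series}.
\end{proof}

\begin{remark}
Two questions remain.
\begin{itemize}
\item Can the bound in Theorem \ref{th:growth} always be replaced by a polynomial?
\item Is $\Ext^\bullet_D(S,S)$ a finitely generated module over the image of
$H^\bullet(D,\CC)$? By Theorem \ref{th:double} and the Artin--Tate lemma, this would
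give the Etingof--Ostrik conjecture for $D$.
\end{itemize}
\end{remark}

\end{document}
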